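\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\def\O{\mathcal O}
\def\Y{\mathcal Y}
\def\D{\mathcal D}
\def\C{\mathcal C}
\def\B{\mathcal B}
\def\M{\mathcal M}
\def\SS{\mathscr S}
\def\m{\mathfrak m}
\def\Z{\mathbb Z}
\def\sHom{\mathcal Hom}
\def\sEnd{\mathcal End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\rk}{rank}

\begin{document}
\title{Cohen--Macaulay representation type of normal surface singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
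We show that a normal surface singularity is Cohen--Macaulay finite if it is log terminal, tame if it is log canonical but not log terminal, and wild otherwise. This settles a conjecture of Drozd, Greuel and Kashuba, without a Gorenstein hypothesis and in every characteristic. The proof adapts the Hecke transforms of Chen and Sun to a reducible exceptional curve, and attaches to each reflexive module a canonical semistable bundle on a root stack.
\end{abstract}

\section{Introduction}

This paper determines, for every normal surface singularity, how complicated its maximal Cohen--Macaulay modules are. Let $(A,\m)$ be a complete normal local domain of dimension two whose residue field $k$ is algebraically closed, of any characteristic. Our conventions are as follows.

\begin{itemize}
\item $X=\Spec A$ and $U=X\setminus\{\m\}$.
\item A \emph{CM module} is a finitely generated reflexive $A$-module. This is the same thing as a vector bundle on $U$.
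\item $X$ is \emph{log terminal} if the log discrepancies of all exceptional divisors over $X$ are positive, and \emph{log canonical} if they are non-negative. They are computed with Mumford's numerical pull-back of $K_X$.
\item When $A$ contains a field we fix a coefficient field $k\subset A$. For a finitely generated commutative $k$-algebra $R$ we put $A_R=\varprojlim (A/\m^n\otimes_kR)$. A \emph{family} over $\Spec R$ is a finitely generated $A_R$-module, flat over $R$, whose fibres at closed points are CM modules.
\end{itemize}

\begin{defi}
We say $A$ has \emph{finite type} if it has finitely many indecomposable CM modules up to isomorphism. If $A$ contains a field, we call it
\begin{itemize}
\item \emph{tame} if it is not of finite type and, for every $r$, finitely many families over smooth affine curves contain all indecomposable CM modules of rank $r$;
\item \emph{wild} if for every finitely generated associative $k$-algebra $\Gamma$ there is a finitely generated $A\otimes_k\Gamma^{op}$-module $\M$, flat over $\Gamma$, with the following property. The functor $\M\otimes_\Gamma-$ sends finite-dimensional $\Gamma$-modules to CM modules, indecomposable ones to indecomposable ones, and non-isomorphic ones to non-isomorphic ones.
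\end{itemize}
\end{defi}

In characteristic zero, $A$ has finite type exactly when $X$ is a quotient singularity, that is, log terminal \cite{He,Au,Es}. Rational double points have finite type in all characteristics \cite{AV}. Kahn \cite{Ka} classified the CM modules over simple elliptic singularities. Drozd, Greuel and Kashuba \cite{DGK} treated cusps and deduced that, in characteristic zero, all log canonical singularities that are not log terminal are tame. They proved that the remaining minimally elliptic singularities are wild, and proposed the following.

\begin{conj}[\cite{DGK}]\label{conj}
A normal surface singularity which is not log canonical is wild.
\end{conj}

Fern\'andez de Bobadilla and Romano-Vel\'azquez \cite{BR} established the resulting trichotomy for complex Gorenstein singularities, with wildness understood as the existence of families of indecomposables of unbounded dimension. To our knowledge the non-Gorenstein case has remained open, as has the classification of finite type in positive characteristic. We prove

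\begin{thm}\label{main}
Let $A$ be as above.
\begin{enumerate}[(I).]
\item If $X$ is not log canonical, then $A$ is not of finite type. If moreover $A$ contains a field, then $A$ is wild.
\item If $X$ is log canonical but not log terminal, then $A$ is not of finite type. If moreover $A$ contains a field, then $A$ is tame.
\item If $X$ is log terminal, then $A$ has finite type.
\end{enumerate}
In particular Conjecture \ref{conj} holds in every characteristic. Also, $A$ has finite type if and only if $X$ is log terminal, and this includes mixed characteristic.
\end{thm}

\begin{rmk}
When $A$ contains a field the three types exclude one another, so each of them characterizes its class of singularities. Only ``tame and wild'' needs an argument. Wildness for $\Gamma=k[x,y]$ gives a two-parameter family of pairwise non-isomorphic indecomposables of bounded rank. There is an $\m$-primary ideal $\mathfrak a$ such that a CM module $M$ is determined by $M/\mathfrak aM$ \cite[Chapter 15]{LW}. Isomorphism between members of two families is therefore a constructible relation. Comparing dimensions, finitely many curves cannot contain the two-parameter family.
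\end{rmk}

The method comes from the work of Chen and Sun \cite{CS} on algebraic tangent cones, which is related to Langton's algorithm \cite{La}. They extend a reflexive sheaf across the exceptional divisor of the blow-up of a smooth point. Hecke transforms along the Harder--Narasimhan filtration then bring all slopes into a window whose length is set by the normal bundle. The negativity of that bundle makes the result essentially unique. We run this process on the exceptional curve of a surface singularity. Taking $N$-th roots of its components divides the length of the window by $N$, and a rounding argument closes the window completely (Theorem \ref{semistable}). The representation type can then be read off from the sign of the log canonical class on the exceptional curve.

Here is the simplest instance. For $A=k[[u^2,uv,v^2]]$ the exceptional curve $E$ has $E^2=-2$. Every extension of the non-free module of rank one has odd degree on $E$, so none has degree zero. After taking a square root of $E$ we may twist by $\frac12E$, and exactly one extension has degree zero. Section \ref{examples} contains examples not covered by the results quoted above.

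The study of CM modules through bundles on the exceptional curve goes back to \cite{AV,Es,Ka}. Enlarging a non-negative extension as far as possible is analogous to Bauer's construction of Zariski decompositions \cite{Ba}. Hada \cite{Ha} has extended \cite{CS} to quasi-regular valuations, and Langer \cite{Lan} has recently proved Wahl's conjecture on local Chern classes. Theorem \ref{semistable} belongs to the same circle of ideas. We use it as a tool, and the new result is Theorem \ref{main}.

\section{Hecke transforms on root stacks}

\subsection{The model and its root stacks}

We consider projective birational morphisms $Y\to X$, with $Y$ normal, whose reduced exceptional curve $E=\sum E_i$ is non-empty and satisfies two conditions.
\begin{itemize}
\item The $E_i$ are smooth. They meet transversally, two at a time, at regular points of $Y$. We call these points \emph{nodes}.
\item Each singular point of $Y$ is the contraction of a chain of smooth rational curves. The chain meets the strict transform of $E$ transversally in a single point, which lies on one of its ends. We call these points \emph{cyclic}.
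\end{itemize}
At a cyclic point $y$, the ring $\widehat\O_{Y,y}$ is the degree zero part of a regular local ring graded by $\Z/n_y$, where $n_y\geq2$. That ring has homogeneous parameters $u,v$, the degree of each generates $\Z/n_y$, and $E$ is given by $v=0$. The pair $(Y,E)$ is dlt. For these facts see \cite[Section 3.3]{Ko}.

Let $g_i$ be the genus of $E_i$ and $s_i$ the number of nodes on it. Put $d_i=-E_i^2>0$ and
\begin{equation}\label{kappa}
\kappa_i=(K_Y+E)\cdot E_i=2g_i-2+s_i+\sum_{y\in E_i\text{ cyclic}}\Big(1-\frac1{n_y}\Big).
\end{equation}
We often use the negativity lemma: an exceptional $\mathbb Q$-divisor $Z$ with $Z\cdot E_i\geq0$ for all $i$ satisfies $Z\le0$.

\begin{lem}\label{model}
We can choose $Y$ so that one of the following holds.
\begin{enumerate}[(a)]
\item All $\kappa_i\geq0$, some $\kappa_i>0$, and $X$ is not log canonical.
\item All $\kappa_i=0$, and $X$ is log canonical but not log terminal.
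\item $E$ is irreducible, $\kappa_1<0$, and $X$ is log terminal.
\end{enumerate}
\end{lem}

\begin{proof}
Start with a resolution having a non-empty simple normal crossing exceptional curve. Suppose $E$ is reducible and $\kappa_i<0$. By (\ref{kappa}), $E_i$ is rational and contains one node and at most one cyclic point. Contracting $E_i$ then gives a model of the same kind. Repeating this, we reach a model where either all $\kappa_i\geq0$, or $E$ is irreducible with $\kappa_1<0$.

Write $K_Y+E\equiv\sum a_iE_i$, so that the $a_i$ are log discrepancies of $X$. By the negativity lemma, some $a_i<0$ in case (a), all $a_i=0$ in case (b), and $a_1>0$ in case (c). Since $(Y,E)$ is dlt, the statements about $X$ follow.
\end{proof}

We fix such a model. Let $\Y_1=[\Spec_Y(\bigoplus_{m\in\Z}\O_Y(mE))/\mathbb G_m]$. This is a regular stack which differs from $Y$ only at the cyclic points, where it has stabilizers $\mu_{n_y}$. Let $D_i\subset\Y_1$ be the reduced divisor over $E_i$.

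For $N\geq1$ let $\rho:\Y_N\to\Y_1$ be the stack of $N$-th roots of all the $D_i$. It is regular and carries Cartier divisors $\D_i$ with $N\D_i=\rho^*D_i$. Put $\D=\sum\D_i$, and let $\pi:\Y_N\to Y$ be the natural map. These stacks are tame in the sense of \cite{AOV}, even when the characteristic divides $N$ or $n_y$. So $\pi_*$ is exact, and $H^2$ vanishes for coherent sheaves on $\Y_N$.

Let $\C_i$ be the orbifold curve over $E_i$ with a point of order $n_y$ at each cyclic point and a point of order $N$ at each node. A point of order $n$ has degree $1/n$, so
\begin{equation}\label{KC}
\deg K_{\C_i}=\kappa_i-s_i/N.
\end{equation}
The stack $\D_i$ is a $\mu_N$-gerbe over $\C_i$. Every coherent sheaf on it decomposes uniquely as
\begin{equation}\label{weights}
\bigoplus_{a=0}^{N-1}W_a(a\D_i),\qquad W_a\text{ a coherent sheaf on }\C_i.
\end{equation}
Degrees on $\D_i$ are normalized by $\deg\O(\D_j)|_{\D_i}=E_i\cdot E_j/N$. We write $Z\cdot E_i$ for $\deg\O(Z)|_{\D_i}$. The Harder--Narasimhan slopes of (\ref{weights}) are those of the $W_a$, shifted by $-ad_i/N$.

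A vector bundle on an orbifold curve $\C$ is the same as a parabolic bundle \cite{Bo}. At a point $P$ of order $n$ it has weights in $\{0,\frac1n,\dots,\frac{n-1}n\}$, where $\O(bP)$ has weight $b/n$ modulo $1$. Serre duality holds with $K_\C$, and
$$\chi(W)=\deg W+(1-g)\rk W-(\text{sum of all weights of }W).$$
We call $W$ \emph{uniform at $P$} if the $n$ possible weights occur equally often. We write $\chi(W',W)=\chi(W'^*\otimes W)$.

\begin{lem}\label{RR}
Let $W,W'$ be vector bundles on $\C$ of ranks $r,r'$.
\begin{enumerate}[(i)]
\item If $W$ is uniform at every point, then $\chi(W',W)=rr'\big(\mu(W)-\mu(W')-\frac12\deg K_\C\big)$.
\item For any $W$ we have $\chi(W,W)\geq-\frac12r^2\deg K_\C$.
\end{enumerate}
\end{lem}

\begin{proof}
In (i) the bundle $W'^*\otimes W$ is uniform, so its weights at a point of order $n$ add up to $\frac12rr'(1-\frac1n)$. In (ii), let $m_b$ be the multiplicities of the weights of $W$ at that point. The weights of $\sEnd W$ add up to $\frac12(r^2-\sum m_b^2)\le\frac12r^2(1-\frac1n)$.
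\end{proof}

\subsection{Optimal extensions}

An \emph{extension} of a CM module $M$ is a vector bundle $V$ on some $\Y_N$ with an isomorphism $V|_U\simeq M|_U$. Extensions exist on every $\Y_N$, since reflexive sheaves on $\Y_N$ are locally free.

\begin{defi}
A vector bundle $V$ on $\Y_N$ is called \emph{non-negative}, \emph{non-positive}, \emph{optimal} or \emph{semistable} if, for every $i$, all Harder--Narasimhan slopes of $V|_{\D_i}$ lie in $[0,\infty)$, $(-\infty,0]$, $[0,d_i/N)$ or $\{0\}$ respectively.
\end{defi}

The next lemma is a version, for several components, of the comparison of pole orders used for uniqueness in \cite{CS}.

\begin{lem}\label{compare}
If $V$ is non-negative and $W$ is non-positive, every map $V|_U\to W|_U$ extends to a map $V\to W$.
\end{lem}

\begin{proof}
Given a non-zero map, let $Z=\sum z_i\D_i$ be the smallest divisor for which it extends to $V\to W(Z)$. The extended map is non-zero on each $\D_i$. Hence
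$$0\le\mu_{\min}(V|_{\D_i})\le\mu_{\max}(W|_{\D_i})+Z\cdot E_i\le Z\cdot E_i$$
for all $i$. By the negativity lemma $Z\le0$.
\end{proof}

Let $F\subset V|_{\D_i}$ be a subbundle with quotient $Q$. The \emph{Hecke transform} of $V$ along $F$ is the kernel of $V\to Q$. We twist it by $\D_i$ and call the result $V^+$. In a local basis adapted to $F$, we obtain $V^+$ by allowing a simple pole along $\D_i$ for the basis vectors that span $F$. So $V^+$ is a vector bundle containing $V$, and as in \cite[Section 2]{CS} there is an exact sequence
\begin{equation}\label{hecke}
0\to Q\to V^+|_{\D_i}\to F(\D_i)\to0.
\end{equation}

\begin{prop}\label{optimal}
Every CM module has an optimal extension on every $\Y_N$.
\end{prop}

\begin{proof}
Choose an extension $V'$, and an effective exceptional divisor $Z$ with $Z\cdot E_i<0$ for all $i$. For $m\gg0$ the extension $V=V'(-mZ)$ is non-negative and $W=V'(mZ)$ is non-positive.

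Suppose $V$ is non-negative but not optimal. Then for some $i$ the maximal destabilizing subbundle $F\subset V|_{\D_i}$ has slope at least $d_i/N$. Both ends of (\ref{hecke}) then have non-negative slopes. For $j\ne i$ the map $V|_{\D_j}\to V^+|_{\D_j}$ is generically bijective, so $\mu_{\min}(V^+|_{\D_j})\geq0$ as well. Thus $V^+$ is again non-negative, and $V\subsetneq V^+\subset W$ by Lemma \ref{compare}. Since $W$ is coherent, the process stops after finitely many steps.
\end{proof}

\subsection{Semistable extensions}

For a semistable bundle $V$ put $M(V)=H^0(U,V)$. By Lemma \ref{compare}, $M(V)=H^0(\Y_N,V)$, and
\begin{equation}\label{ff}
\Hom(V,W)=\Hom_A(M(V),M(W))\qquad\text{for semistable }V,W.
\end{equation}
In particular a CM module has at most one semistable extension on $\Y_N$.

\begin{thm}\label{semistable}
For every $r$ there is an $N$ such that every CM module of rank $r$ has a semistable extension on $\Y_N$.
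\end{thm}

\begin{proof}
Let $V$ be an optimal extension on $\Y_{N_0}$, where $N_0$ will be chosen below. We keep the filtrations underlying $V$ and move its weights.

\emph{Step 1: changing the weights.} Locally $V$ is a direct sum of line bundles. Put $\bar V=\rho_*V$. After discarding repetitions, the subsheaves $\rho_*V(-a\D_i)$, $0\le a\le N_0$, form a chain
$$\bar V=L_{i,1}\supset\dots\supset L_{i,m_i}\supset L_{i,m_i+1}=\bar V(-D_i).$$
The quotients $G_{i,s}=L_{i,s}/L_{i,s+1}$ are non-zero vector bundles on $D_i$, so $m_i\le r$. Let $N_0\alpha_{i,s}$ be the largest $a$ that gives $L_{i,s}$. Then $\alpha=(\alpha_{i,s})$ lies in the polytope
$$\Delta=\{\beta:\ 0\le\beta_{i,1}\le\dots\le\beta_{i,m_i}\le1\text{ for all }i\}.$$

Let $\beta\in\Delta$ be rational, with common denominator $N$. Define $V(\beta)$ to be the extension on $\Y_N$ that equals $\sum_s\rho^*L_{i,s}(N\beta_{i,s}\D_i)$ at the generic point of $\D_i$. Locally $\bar V$ has a basis adapted to the one or two chains passing through the point. In such a basis, $V(\beta)$ allows a pole $N\beta_{i,s}\D_i$ for the vectors belonging to $G_{i,s}$. In particular $V(\alpha)=V$.

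\emph{Step 2: degrees.} In these bases the transition matrices of $V(\beta)|_{\D_i}$ are block triangular with respect to $s$. If $\beta_{i,1}=0$ and $\beta_{i,m_i}=1$, this holds after we permute the indices cyclically so that those with $\beta_{i,s}=1$ come first.

Hence $V(\beta)|_{\D_i}$ is an iterated extension of bundles $G_{i,s}(\beta)$. Here $G_{i,s}(\beta)$ is obtained from $G_{i,s}(N\beta_{i,s}\D_i)$ by allowing poles at the nodes. At a node on $D_j$ these poles are prescribed by the filtration that the chain $L_{j,\bullet}$ induces on the fibre of $G_{i,s}$, with weights $\beta_{j,t}$.

Subbundles of $G_{i,s}(\beta)$ correspond bijectively to subbundles $H\subset G_{i,s}$. The subbundle corresponding to $H$ has degree
$$\ell_H(\beta)=\deg H-\rk(H)\,d_i\,\beta_{i,s}+\sum_{j\neq i}\sum_t m_{j,t}(H)\,\beta_{j,t}.$$
Here $m_{j,t}(H)$ is the dimension of the $t$-th graded piece of the fibre of $H$, summed over the points of $D_i\cap D_j$. It follows that $V(\beta)$ is semistable as soon as
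\begin{equation}\label{system}
\ell_H(\beta)\le0\ \text{ for all }H\subset G_{i,s},\qquad-\ell_{G_{i,s}}(\beta)\le0,\qquad\text{for all }i,s.
\end{equation}

The bundles $G_{i,s}(\alpha)$ are the non-zero summands of $V|_{\D_i}$ in (\ref{weights}). Since $V$ is optimal, all the left-hand sides in (\ref{system}) are at most $\delta=r\max_id_i/N_0$ at $\beta=\alpha$. We assume $\delta\le1$.

\emph{Step 3: rounding.} The linear parts of the affine functions in (\ref{system}) belong to a finite set depending only on $Y$ and $r$. Let $c$ bound their absolute values on all the polytopes $\Delta$ that can occur. The constant terms lie in $(\prod_yn_y)^{-1}\Z$. They are at most $c+1$, because $\delta\le1$. An inequality with constant term less than $-c$ holds on all of $\Delta$, and we discard it.

What remains of (\ref{system}) is thus one of finitely many finite systems of rational inequalities, on finitely many polytopes. The list depends only on $Y$ and $r$. If a system in the list has no solution, the maximum of its left-hand sides has a positive minimum on the compact set $\Delta$. Choose $N_0$ so that $\delta$ is smaller than all these minima. Then (\ref{system}) has a solution, and hence a rational one.

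Finally, fix one rational solution for each solvable system in the list. Any common denominator $N$ of these solutions works.
\end{proof}

\subsection{Bundles on the exceptional curve}

Let $\SS_N$ be the category of vector bundles on $\D\subset\Y_N$ whose restriction to every $\D_i$ is semistable of degree zero. A morphism in $\SS_N$ has constant rank on each $\D_i$, by semistability. Its rank is then constant on the connected reduced curve $\D$. So its kernel and cokernel are vector bundles, and they lie in $\SS_N$. Thus $\SS_N$ is an abelian category of finite length, closed under extensions in the category of coherent sheaves. A \emph{brick} is an object whose endomorphism ring is $k$. Simple objects are bricks.

A vector bundle on $\D$ consists of vector bundles on the $\D_i$ together with isomorphisms over the nodes. Hence vector bundles on $\D$ form an algebraic stack, locally of finite type over $k$. It is smooth because $H^2$ vanishes. The objects of $\SS_N$ of a given rank form an open substack of finite type.

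By (\ref{ff}), the following holds for semistable bundles $V$ and $W$:
\begin{equation}\label{reflect}
\begin{gathered}
\text{if }M(V)\simeq M(W),\text{ then }V|_\D\simeq W|_\D;\\
\text{if }V|_\D\text{ is indecomposable, then so is }M(V).
\end{gathered}
\end{equation}

\begin{lem}\label{lift}
\begin{enumerate}[(i)]
\item Every vector bundle on $\D$ is the restriction of a vector bundle on $\Y_N$.
\item Suppose $A$ contains a field. Let $T=\Spec R$ be a smooth variety, and let $\B$ be a vector bundle on $\D\times T$ with all closed fibres in $\SS_N$. After replacing $T$ by a dense affine open subset, there is a family $\M$ over $T$ with the following property. For every $R$-module $L$ of finite length, $\M\otimes_RL\simeq M(V_L)$ for a semistable bundle $V_L$ with $V_L|_\D\simeq\B\otimes_RL$.
\end{enumerate}
\end{lem}

\begin{proof}
The obstructions to lifting from $n\D$ to $(n+1)\D$, or from $n\D\times T$ to $(n+1)\D\times T$, lie in groups $H^2$ that vanish. Grothendieck's existence theorem for proper stacks \cite{Ol} now gives (i). In (ii) it gives a vector bundle $\mathcal V$ on $\Y_N\times_A\Spec A_R$ that lifts $\B$.

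Put $V_L=\mathcal V\otimes_RL$. This is a vector bundle on $\Y_N$. It is semistable, because $\B\otimes_RL$ is an iterated extension of fibres of $\B$.

The scheme $Y$ is covered by two affine open sets. Their \v Cech complex $C^0\to C^1$ for $\mathcal V$ consists of flat $R$-modules, and $C^\bullet\otimes_RL$ computes the cohomology of $V_L$. The module $H^1(\mathcal V)$ is finitely generated over $A_R$ and killed by a power of $\m$. So it is finitely generated over $R$, and after shrinking $T$ it is flat over $R$. Then $\M=H^0(\mathcal V)$ is flat over $R$, and $\M\otimes_RL=H^0(\Y_N,V_L)=M(V_L)$.
\end{proof}

Let $\omega$ be the line bundle $\O(K_Y+E)$ on $\Y_1$, pulled back to $\Y_N$. Its degree on $\D_i$ is $\kappa_i$.

\begin{lem}\label{duality}
For vector bundles $B,B'$ on $\D$ we have $\Ext^1(B,B')^*\simeq\Hom(B',B\otimes\omega)$.
\end{lem}

\begin{proof}
Write $B^*\otimes B'=V|_\D$, using Lemma \ref{lift}. The sheaf $\pi_*V$ is Cohen--Macaulay. We have $\sHom(\pi_*V,\omega_Y)=\pi_*(V^*\otimes\omega(-\D))$, since both sides are reflexive and they agree in codimension one. The same formula applies to $V(-\D)$. Dualizing
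$$0\to\pi_*V(-\D)\to\pi_*V\to\pi_*(V|_\D)\to0$$
therefore gives
$$\sHom_E(\pi_*(V|_\D),\omega_E)=\mathcal Ext^1_Y(\pi_*(V|_\D),\omega_Y)=\pi_*((V^*\otimes\omega)|_\D).$$
Now apply Serre duality on the projective curve $E$.
\end{proof}

\section{Proof of the Main Theorem}

\subsection{Proof of (I)}

We are in case (a) of Lemma \ref{model}, say with $\kappa_1>0$. The plan is to find one simple object of $\SS_N$ with three independent self-extensions.

\subsubsection{Bundles on the components}

The following dimension count is of a familiar kind. We include it because it is needed in every characteristic.

\begin{lem}\label{stable}
Let $\C$ be an orbifold curve with $\deg K_\C>0$, and let $\mu\in\mathbb Q$. For all sufficiently divisible $r$ there is a stable bundle on $\C$ of rank $r$ and slope $\mu$ that is uniform at every point.
\end{lem}

\begin{proof}
For sufficiently divisible $r$, a suitable direct sum of line bundles is uniform, of rank $r$ and slope $\mu$. So the stack $\mathfrak B$ of bundles $W$ with these invariants is non-empty. It is smooth of pure dimension $-\chi(W,W)$.

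Consider pairs $W'\subset W$, where $W'$ is a subbundle with fixed rank $0<r'<r$, fixed slope $\mu'\geq\mu$, and fixed weights. Deformations of a pair are governed by the bundle of endomorphisms of $W$ that preserve $W'$. Hence the stack of pairs is smooth of dimension $\dim\mathfrak B+\chi(W',W/W')$. By Lemma \ref{RR},
$$\chi(W',W/W')=\chi(W',W)-\chi(W',W')\le-\tfrac12r'(r-r')\deg K_\C<0.$$
The forgetful map to $\mathfrak B$ is representable and of finite type, so its image has smaller dimension than $\mathfrak B$. Over a quasi-compact open substack of $\mathfrak B$ only finitely many numerical types of such $W'$ occur. A general $W$ is therefore stable.
\end{proof}

Fix an odd $N$ so large that $\deg K_{\C_i}>0$ whenever $\kappa_i>0$. This is possible by (\ref{KC}).

\begin{lem}\label{components}
Let $r$ be sufficiently divisible. For every $i$ and every $0\le a<N$ there is a semistable bundle $W_{i,a}$ on $\C_i$, of rank $r$ and slope $ad_i/N$, that is uniform at the nodes. If $\kappa_i>0$, it can be chosen stable and uniform at every point.
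\end{lem}

\begin{proof}
If $\kappa_i>0$ we use Lemma \ref{stable}. Suppose $\kappa_i=0$. Then $E_i\neq E$, so $s_i\geq1$. By (\ref{kappa}), $E_i$ is rational and there are two possibilities.

\emph{$E_i$ has two nodes $P_1,P_2$ and no cyclic point.} Then $d_i\in\Z$. We take copies of
$$\bigoplus_{b=0}^{N-1}\O\big(bP_1+(ad_i-b)P_2\big).$$

\emph{$E_i$ has one node $P$ and two cyclic points $Q_1,Q_2$, both of order two.} Each $Q_j$ contributes $\frac12$ to $E_i^2$, so again $d_i\in\Z$. Twisting by $\O(ad_iP)$ reduces us to the case $a=0$.

Fix three distinct lines in $k^2$. For $0\le b<N/2$, let $W_b$ be obtained from $\O(-Q_2-bP)\otimes k^2$ by allowing the additional poles $Q_1$, $Q_2$ and $2bP$ in these three directions respectively. Then $\deg W_b=0$, and the weights of $W_b$ at $P$ are $\pm b/N$ modulo $1$.

A line subbundle of $W_b$ comes from a subbundle $\O(-e)\subset\O\otimes k^2$ on $\mathbb P^1$. Its degree is
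$$-e-\frac12-\frac bN+\frac{\epsilon_1}2+\frac{\epsilon_2}2+\frac{2b\epsilon_3}N,$$
where $\epsilon_j\in\{0,1\}$ records whether it passes through the $j$-th direction. If $e\geq1$, this is negative. If $e=0$, at most one $\epsilon_j$ is non-zero, and the degree is at most zero. So $W_b$ is semistable. The bundle $W_0\oplus\bigoplus_{0<b<N/2}W_b^{\oplus2}$ is uniform at $P$, and we take copies of it.
\end{proof}

\begin{prop}\label{simple}
The category $\SS_N$ has a simple object $S$ with $\dim\Ext^1(S,S)\geq3$.
\end{prop}

\begin{proof}
Take $r$ as in Lemma \ref{components}, with $r^2\deg K_{\C_1}\geq4$. The bundle
$$B_i=\bigoplus_{a=0}^{N-1}W_{i,a}(a\D_i)$$
on $\D_i$ is semistable of degree zero and rank $Nr$. At each node, the stabilizer $\mu_N\times\mu_N$ acts on its fibre by a multiple of the regular representation. The fibres of $B_i$ and $B_j$ at a common node are therefore isomorphic, and the $B_i$ glue to an object $B\in\SS_N$.

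Let $S\subset B$ be a simple subobject. Then $S|_{\D_1}$ is a non-zero subbundle of degree zero in $B_1$, and $B_1$ is a direct sum of stable bundles of degree zero. So some $W_{1,a}(a\D_1)$ is a direct summand of $S|_{\D_1}$. Restriction from $\D$ to $\D_1$ is surjective on $H^1$. By Lemma \ref{RR}(i),
$$h^1(\D,\sEnd S)\geq h^1(\C_1,\sEnd W_{1,a})=1+\tfrac12r^2\deg K_{\C_1}\geq3.\qedhere$$
\end{proof}

\subsubsection{The wild family}

Choose a smooth chart $T=\Spec R$ of the stack of bundles on $\D$, with $T$ irreducible and with $S$ as one of the fibres of the universal bundle $\B$. After shrinking $T$ around that point, every fibre $\B_t$ is a brick in $\SS_N$. Since $\chi(\sEnd\B_t)$ is constant, $\dim\Ext^1(\B_t,\B_t)\geq3$ for all $t$. The Kodaira--Spencer map is surjective at every point, because $T$ is a smooth chart. If $A$ contains a field, we shrink $T$ once more so that Lemma \ref{lift}(ii) gives a family $\M$.

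Pick a closed point $t$, and a three-dimensional subspace of the tangent space at $t$ on which the Kodaira--Spencer map is injective. This subspace defines a surjection
$$R\to\Lambda=k[z_1,z_2,z_3]/(z_1,z_2,z_3)^2.$$
Consider the exact functor $\Phi(L)=\B\otimes_RL$ from finite-dimensional $\Lambda$-modules to $\SS_N$.

We claim that $\Phi$ is bijective on $\Hom(L,L')$ and injective on $\Ext^1_\Lambda(L,L')$, for all $L$ and $L'$. For $L=L'=k$ this says that $\B_t$ is a brick and that the Kodaira--Spencer map is injective on the chosen subspace. The general case follows from the long exact sequences and the five lemma, by induction first on the length of $L'$ and then on the length of $L$. In particular $\Phi$ is fully faithful.

The algebra $\Lambda$ is wild. Indeed, a $k\langle x,y\rangle$-module $L$ gives the $\Lambda$-module $L\oplus L$ with
$$z_1(l,l')=(0,l),\qquad z_2(l,l')=(0,xl),\qquad z_3(l,l')=(0,yl).$$
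Morphisms between such modules are block triangular, with two equal diagonal blocks that are $k\langle x,y\rangle$-linear. So this construction preserves indecomposability and non-isomorphy. It is classical that the finite-dimensional modules over any finitely generated algebra $\Gamma$ embed fully faithfully into $k\langle x,y\rangle$-modules, by means of a bimodule that is free of finite rank over $\Gamma$. Composing the two constructions gives a $\Lambda$--$\Gamma$-bimodule $P$, free of finite rank over $\Gamma$, such that $P\otimes_\Gamma-$ preserves indecomposability and non-isomorphy.

In particular $\SS_N$ has infinitely many indecomposable objects. By Lemma \ref{lift}(i) and (\ref{reflect}), $A$ is not of finite type.

Now suppose $A$ contains a field. The bimodule $(\M\otimes_R\Lambda)\otimes_\Lambda P$ is finitely generated over $A\otimes_k\Gamma^{op}$ and flat over $\Gamma$. By Lemma \ref{lift}(ii), it sends a $\Gamma$-module $L$ to a CM module $M(V)$ with $V|_\D\simeq\Phi(P\otimes_\Gamma L)$. By (\ref{reflect}) it has the required properties, so $A$ is wild. \qed

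\subsection{Proof of (II)}

\subsubsection{Reduction to the exceptional curve}

The following proposition applies in cases (b) and (c) of Lemma \ref{model}. It takes the place of Kahn's reduction theorem \cite{Ka}.

\begin{prop}\label{full}
Suppose all $\kappa_i\le0$. Then restriction to $\D$ gives a bijection between isomorphism classes of semistable bundles on $\Y_N$ and of objects of $\SS_N$. It matches the indecomposable objects on the two sides.
\end{prop}

\begin{proof}
Let $V,W$ be semistable and put $\mathcal H=\sHom(V,W)$. We first show that
\begin{equation}\label{vanish}
H^1\big(\mathcal H(-\D)/\mathcal H(-\D-Z)\big)=0
\end{equation}
for every effective divisor $Z=\sum z_i\D_i$, by induction on $\sum z_i$.

If $Z\neq0$, there is an $i$ with $Z\cdot E_i<0$, and then $z_i>0$. By the inductive hypothesis for $Z-\D_i$, it suffices to show that $H^1(\D_i,\mathcal H(-Z'))=0$, where $Z'=Z+\D-\D_i$. This group is dual to
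$$\Hom\big(W(-Z')|_{\D_i},\ V|_{\D_i}\otimes K_{\C_i}\big).$$
The source is semistable of slope $-Z\cdot E_i-s_i/N$. By (\ref{KC}), the target is semistable of the smaller slope $\kappa_i-s_i/N$. So the group vanishes, and (\ref{vanish}) follows.

Take for $Z$ a large multiple of a divisor with $Z\cdot E_i<0$ for all $i$. Serre vanishing on $Y$ gives $H^1(\mathcal H(-\D-Z))=0$. With (\ref{vanish}) we obtain $H^1(\mathcal H(-\D))=0$. Hence every map $V|_\D\to W|_\D$ lifts to a map $V\to W$.

A lift of an isomorphism is an isomorphism, because every non-empty closed subset of $Y$ meets $E$. Together with Lemma \ref{lift}(i), this gives the bijection. If $V|_\D$ decomposes, we lift the two summands and conclude that $V$ decomposes. The converse is clear.
\end{proof}

\subsubsection{The indecomposable objects}

We are now in case (b), so tensoring with $\omega$ is an autoequivalence of $\SS_N$. Let $S,S'$ be simple. By Lemma \ref{duality}, $\Ext^1(S,S')$ is one-dimensional if $S'\simeq S\otimes\omega$, and zero otherwise.

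We use Gabriel's criterion \cite[8.3]{Ga}. Consider a $k$-linear abelian category of finite length whose simple objects are bricks. Suppose that, for every simple $S$, both $\sum_{S'}\dim\Ext^1(S,S')$ and $\sum_{S'}\dim\Ext^1(S',S)$ are at most one. Then every indecomposable object is uniserial, that is, it has a unique composition series. This applies to $\SS_N$.

We claim that for each simple $S$ and each $l\geq1$ there is a unique uniserial object $S^{[l]}$ of length $l$ with simple quotient $S$, and that its socle is $S\otimes\omega^{l-1}$. Suppose this is known for $l$. For a simple object $S'$ we have
$$\Ext^1(S^{[l]},S')^*\simeq\Hom(S',S^{[l]}\otimes\omega).$$
This space is one-dimensional if $S'\simeq S\otimes\omega^l$, and zero otherwise. So the only candidate for $S^{[l+1]}$ is the non-split extension
\begin{equation}\label{tube}
0\to S\otimes\omega^l\to S^{[l+1]}\to S^{[l]}\to0.
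\end{equation}
Since $H^1$ is right exact on $\D$, restriction of extension classes to the socle of $S^{[l]}$ is a surjection between one-dimensional spaces. Thus (\ref{tube}) stays non-split over the socle, and $S^{[l+1]}$ is uniserial. This proves the claim.

The objects $\O_\D^{[l]}$ give indecomposable CM modules of every rank $l$. So $A$ is not of finite type.

\subsubsection{Families}

Suppose $A$ contains a field. Fix $r$, and take $N$ as in Theorem \ref{semistable}. By Proposition \ref{full}, the indecomposable CM modules of rank $r$ correspond to the objects $S^{[l]}\in\SS_N$ with $l\cdot\rk S=r$.

Consider the bricks $B\in\SS_N$ of rank at most $r$ with $\dim\Ext^1(B,B)\le1$. They form a smooth stack of finite type, which is a $\mathbb G_m$-gerbe over an algebraic space of dimension at most one. It contains all simple objects of rank at most $r$. These form a constructible subset, because the non-simple objects are the image of a stack of extensions of finite type. Hence there are finitely many smooth affine curves $T$, and bundles $\mathcal S$ on $\D\times T$, whose closed fibres are exactly the simple objects of rank at most $r$. We allow constant families here.

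Suppose we have a bundle $\mathcal S^{[l]}$ on $\D\times T$ with fibres $(\mathcal S_t)^{[l]}$. The module
$$H^1\big(\D\times T,\ \sHom(\mathcal S^{[l]},\mathcal S\otimes\omega^l)\big)$$
commutes with base change and has one-dimensional fibres, so it is a line bundle on $T$. We cover $T$ by finitely many affine open sets on which it is trivial. On each of them a generator defines an extension $\mathcal S^{[l+1]}$ with fibres (\ref{tube}).

By induction on $l$, finitely many bundles over smooth affine curves contain all indecomposable objects of rank $r$. Lemma \ref{lift}(ii) turns them into families of CM modules after finitely many points are removed. We put the finitely many missing modules into constant families. Thus $A$ is tame. \qed

\subsection{Proof of (III)}

We are in case (c). There are no nodes, so $\C=\C_1$ does not depend on $N$, and $\deg K_\C=\kappa_1<0$. By (\ref{weights}), an object of $\SS_N$ is a sum $\bigoplus_aW_a(a\D)$, where $W_a$ is semistable of slope $ad_1/N$.

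If $W,W'$ are semistable bundles on $\C$ of the same slope, then
$$\Ext^1(W,W')^*=\Hom(W',W\otimes K_\C)=0.$$
So the indecomposable objects of $\SS_N$ are given by stable bundles. By Theorem \ref{semistable} and Proposition \ref{full}, we obtain a rank-preserving bijection
\begin{equation}\label{mckay}
\{\text{indecomposable CM modules}\}\longleftrightarrow\{\text{stable bundles on }\C\text{ with slope in }[0,d_1)\}.
\end{equation}
It does not depend on $N$, since pulling back from $\Y_N$ to $\Y_{NN'}$ leaves the bundles $W_a$ unchanged.

A stable bundle $W$ has $\chi(W,W)=1$. By Lemma \ref{RR}(ii),
\begin{equation}\label{rankbound}
(\rk W)^2\le2/|\kappa_1|.
\end{equation}
So only finitely many ranks, degrees and weights occur on the right of (\ref{mckay}). If two stable bundles $W,W'$ share these invariants, then $\chi(W,W')=\chi(W,W)=1$. Hence $\Hom(W,W')\neq0$, and $W\simeq W'$. Thus $A$ has finite type. \qed

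\section{Examples}\label{examples}

\noindent\textbf{Example 1.} Let the minimal resolution consist of a rational $(-3)$-curve and three disjoint $(-2)$-curves, each meeting it transversally once. This singularity is log terminal and not Gorenstein. Contracting the $(-2)$-curves gives $\C=\mathbb P^1(2,2,2)$, with $d_1=\frac32$ and $\kappa_1=-\frac12$. By (\ref{rankbound}), indecomposable CM modules have rank at most two.

There are four line bundles on $\C$ of each degree in $\frac12\Z$, and so twelve with slope in $[0,\frac32)$. A stable bundle of rank two has $\chi(W,W)=1$, which forces it to be uniform at all three points. Its slope then lies in $\frac14+\frac12\Z$. One such bundle is obtained from $\O^{\oplus2}$ by allowing poles at the three points in three distinct directions. Its twists give one stable bundle for each of these slopes, and three of the slopes lie in $[0,\frac32)$.

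By (\ref{mckay}), there are exactly twelve indecomposable CM modules of rank one and three of rank two. This holds in every characteristic, including characteristic two.

\medskip

\noindent\textbf{Example 2.} Let the minimal resolution consist of two rational $(-3)$-curves $E_1,E_2$ meeting transversally once, and four disjoint $(-2)$-curves, two attached to each. Contracting the $(-2)$-curves gives $\kappa_1=\kappa_2=0$, so $A$ is tame if it contains a field. In characteristic zero this follows from \cite{DGK}, by passing to a double cover that is a cusp. Theorem \ref{main} gives it in characteristic two as well, where that descent argument does not apply.

Now replace one of the $(-2)$-curves attached to $E_1$ by a $(-3)$-curve. The singularity is rational, and it is neither Gorenstein nor weighted homogeneous. We have $\kappa_1=\frac16$ and $\kappa_2=0$, so $A$ is wild.

The roots are essential to the construction here. For $N=1$ the curves $\C_1$ and $\C_2$ are $\mathbb P^1(2,3)$ and $\mathbb P^1(2,2)$, and every vector bundle on either of them is a sum of line bundles. For $N=7$ we get $\C_1=\mathbb P^1(2,3,7)$, whose canonical degree is $\frac1{42}$, and Proposition \ref{simple} applies.

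\end{document}
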